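\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\CPSH}{\mathrm{CPSH}}
\newcommand{\Xan}{X^{\rm an}}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}

\title{Coupled free energy and K\"ahler--Einstein metrics over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over a $p$-adic field $\K$, with a rational point and a regular projective model. A metric on $\pm K_X$ defines a volume form on $X(\K)$. We call the metric K\"ahler--Einstein if this volume form is proportional to its non-Archimedean Monge--Amp\`ere measure. We prove $p$-adic versions of the Calabi--Yau and Aubin--Yau theorems, and we prove that a K-stable Fano manifold has a continuous $p$-adic K\"ahler--Einstein metric. For Fano manifolds with good reduction, K-stability is equivalent to coercivity of the $p$-adic free energy, with a uniform slope, over all finite extensions of $\K$.

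We also carry out the $p$-adic extension of the probabilistic approach suggested by Berman. The point processes defined by Slater determinants satisfy a large deviation principle at every inverse temperature $\beta>-\delta$, where $\delta$ is the delta-invariant. All results hold in the coupled setting, with no condition on the volumes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$. Over $\mathbb C$, a positively curved metric on $\pm K_X$ defines two measures, its Monge--Amp\`ere measure and a volume form. It is K\"ahler--Einstein when the two are proportional. Such a metric exists when $K_X$ is ample \cite{Au,Yau} and when $X$ is a K-stable Fano manifold \cite{CDS,Ti}.

Berman characterized the K\"ahler--Einstein volume form as the minimizer of a free energy \cite{Ber13}. For $K_X$ ample he also obtained it as the many-particle limit of a canonical point process \cite{Ber17}. The corresponding statements for Fano manifolds were conjectured by him, see \cite{Ber21} and \cite[Conjecture 15]{XZ}. Aoi--Nakamura \cite{AN} extended the free energy to the coupled K\"ahler--Einstein metrics of Hultgren--Witt Nystr\"om \cite{HW}. They proved a large deviation principle (LDP) at positive temperature, assuming equal volumes and a conjecture of Hultgren on Fekete points.

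Volume forms, Monge--Amp\`ere measures and Slater determinants also make sense over a $p$-adic field, and Berman suggested that his approach should extend to that setting \cite{Ber21}. In this paper we establish such a theory. It has three parts.
\begin{itemize}
\item We solve the Monge--Amp\`ere equation for $p$-adic volume forms, and the K\"ahler--Einstein equation for $K_X>0$, by continuous metrics.
\item We show that the algebraic delta-invariant governs the $p$-adic free energy. This gives K\"ahler--Einstein metrics on K-stable Fano manifolds.
\item We prove the LDP at positive and at negative temperature, down to the delta-invariant.
\end{itemize}

Let $\K$ be a finite extension of $\mathbb Q_p$, with ring of integers $\OO$, uniformizer $\varpi$, residue field $\mathbb F_q$ and $|\varpi|=q^{-1}$. We assume the following throughout.

\begin{hypo}\label{hyp}
$X$ is geometrically connected, $M:=X(\K)$ is non-empty, and $X$ has a regular projective model $\mathcal X$ over $\OO$.
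\end{hypo}

A regular model exists in the case of good or strictly semistable reduction. For a smooth geometrically connected projective variety over a number field, the hypothesis holds at all but finitely many finite places.

Fix ample $\mathbb Q$-line bundles $L_1,\dots,L_m$ with Fubini--Study reference metrics, and a probability measure $dV$ on $M$ with positive locally constant density. We identify metrics with functions on the Berkovich space $\Xan\supset M$. We write $\MA$ for the Chambert-Loir measure, normalized to have mass one. For $\beta\in\mathbb R$ we look for continuous plurisubharmonic (psh) metrics $\varphi_i$ on $L_i$ such that
\begin{equation}\label{KE}
\MA(\varphi_1)=\dots=\MA(\varphi_m)=\frac{e^{\beta\sum_i\varphi_i}dV}{\int_M e^{\beta\sum_i\varphi_i}dV}.
\end{equation}
Suppose that $\sum_i L_i=\pm K_X$, that $dV$ is the normalized volume form of the reference metric, and that $\beta=\pm1$. Then \eqref{KE} is independent of the reference data. We call its solutions \emph{coupled K\"ahler--Einstein metrics}, or \emph{K\"ahler--Einstein metrics} if $m=1$.

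As in \cite{Ber13,AN}, the \emph{coupled free energy} of $\mu\in\mathcal P(M)$ is
$$F_\beta(\mu)=\Ent(\mu)+\beta E^{\rm cp}(\mu),\qquad E^{\rm cp}=\sum_iE_i .$$
Here $\Ent$ is the entropy relative to $dV$ and $E_i$ is the pluricomplex energy for $L_i$. We set $F_\beta(\mu)=+\infty$ if $\Ent(\mu)=+\infty$.

For $N\to\infty$, choose sufficiently divisible integers $k_i$ such that $N_i:=\dim H^0(X,k_iL_i)\le N$ and $N_i/N\to1$. This is possible whatever the volumes of the $L_i$ are. Let $S_i$ be an $\OO$-basis of the lattice of sections of $k_iL_i$ with supremum norm at most one. Put
$$H^{(N)}=-\sum_i\frac1{k_i}\log|\det S_i(x_1,\dots,x_{N_i})|,\qquad \mu^{(N)}_\beta=\frac{e^{-\beta H^{(N)}}dV^{\otimes N}}{Z_{N,\beta}},$$
where $Z_{N,\beta}$ is the normalizing constant. Let $\Gamma_{N,\beta}$ be the law of the empirical measure $\delta_N=\frac1N\sum_l\delta_{x_l}$. If $m=1$, $L_1=\pm K_X$, $N=N_1$ and $\beta=\pm1$, then $\mu^{(N)}_\beta$ is the normalization of the canonical measure $|\det S_1|^{\pm1/k_1}$ on $M^N$.

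\subsection{Canonically polarized case}

We begin with the counterpart of Yau's theorem.

\begin{thm}[Theorem \ref{CY}]
Let $L$ be ample, and let $\mu$ be a probability measure on $M$ with density in $L^2(dV)$. There is a continuous psh metric on $L$, unique up to a constant, whose Monge--Amp\`ere measure is $\mu$.
\end{thm}

\begin{thm}[Theorems \ref{AY} and \ref{LDP}]\label{main+}
Let $\beta\ge0$. Equation \eqref{KE} has a solution, unique up to constants, and its Monge--Amp\`ere measure is the only minimizer of $F_\beta$. The laws $\Gamma_{N,\beta}$ satisfy an LDP with speed $N$ and rate function $F_\beta-\inf F_\beta$.

In particular, if $K_X$ is ample, then $X$ has a unique K\"ahler--Einstein metric up to a constant, and the canonical point processes converge to its volume form.
\end{thm}

\subsection{Fano case}

The coupled delta-invariant \cite{FO,BlJ,RTZ} is
$$\delta=\inf_D\frac{A_X(D)}{\sum_iS_{L_i}(D)}>0 .$$
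Here $D$ runs over the prime divisors over $X_{\overline\K}$, $A_X$ is the log discrepancy, and $S_{L}$ is the expected vanishing order. Its $p$-adic analytic counterpart is
$$\delta_\K=\sup\{\gamma\ge0\mid F_{-\gamma}\text{ is bounded from below}\}.$$

\begin{thm}[Theorem \ref{threshold}]
We have $\delta\le\delta_\K\le A_X(D)/\sum_iS_{L_i}(D)$ for every prime divisor $D$ over $X$ which has a smooth $\K$-point.
\end{thm}

\begin{thm}[Theorems \ref{exist} and \ref{LDP-}]\label{main-}
Let $-\delta<\beta<0$. Then $F_\beta$ has a minimizer, and every minimizer is the Monge--Amp\`ere measure of a solution of \eqref{KE}. Moreover $Z_{N,\beta}<\infty$ for large $N$, we have $-\frac1N\log Z_{N,\beta}\to\inf F_\beta$, and $\Gamma_{N,\beta}$ satisfies an LDP with speed $N$ and rate function $F_\beta-\inf F_\beta$.
\end{thm}

A Fano manifold is K-stable if and only if $\delta(-K_X)>1$ \cite{FO,BlJ,LXZ}. We obtain a $p$-adic theorem of Yau--Tian--Donaldson type.

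\begin{cor}\label{YTD}
Let $X$ be a Fano manifold, $m=1$ and $L_1=-K_X$.
\begin{enumerate}
\item If $X_{\overline\K}$ is K-stable, then $X$ has a K\"ahler--Einstein metric, and the canonical point processes concentrate exponentially fast on the set of K\"ahler--Einstein volume forms.
\item Assume that $X$ has good reduction. Then $X_{\overline\K}$ is K-stable if and only if there is $\e>0$ such that $F_{-1-\e}$ is bounded from below over every finite extension of $\K$.
\end{enumerate}
The same holds for a decomposition $-K_X=\sum_iL_i$, with K-stability replaced by $\delta>1$.
\end{cor}

We do not prove that the minimizer is unique for $\beta<0$, and we make no claim about the conjectures over $\mathbb C$.

The non-Archimedean Monge--Amp\`ere equation was solved by Boucksom--Favre--Jonsson \cite{BFJ15} in residue characteristic zero. Fang--Gubler--K\"unnemann \cite{FGK} solved it in mixed characteristic, assuming resolution of singularities. See \cite{Wu,FHX} for recent progress on psh envelopes. In \cite{BFJ15,FGK} the measure lives on a skeleton, whereas ours lives on the rational points. From \cite{FGK} we take the use of the test ideals of \cite{BMP} to regularize metrics, which goes back to Demailly \cite{Dem}. Our uniform estimate follows Ko\l odziej \cite{Kol}, with an auxiliary equation as in \cite{GPT}. The passage from basis type divisors to coercivity is inspired by Zhang's work over $\mathbb C$ \cite{Zh}.

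The main new idea is to reveal the points $x_1,\dots,x_N$ one $p$-adic digit at a time. At each depth, the size of the Slater determinant is given by an exact extremal problem for lattices. The extremal lattice also bounds the degree of the determinant modulo $\varpi$, and this degree controls the effect of all later digits.

Section 2 sets up the functionals and proves the basic estimates. Section 3 solves the Monge--Amp\`ere equation and treats $\beta\ge0$. Section 4 brings in the delta-invariant and treats $\beta<0$.

\section{Potentials and functionals over a $p$-adic field}

Replacing $L_i$ by $rL_i$ and $\beta$ by $\beta/r$, we assume that each $L_i$ is very ample, with reference metric $\log\max_a|\sigma_a|$ for some generating sections $\sigma_a$. The letter $L$ denotes one of the $L_i$ or their sum. Constants $C$ may change from line to line. We write $V(\Omega)=\int_\Omega dV$ and $\mathbf P=dV^{\otimes N}$.

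\subsection{Potentials and balls}

For $s\in H^0(X,kL)$, let $|s|$ be the pointwise norm for the reference metric, and let $\|s\|=\sup_{\Xan}|s|$. Put $N_k=\dim H^0(X,kL)$ and $\Lambda_k=\{\|s\|\le1\}$. Let $\vol$ be the Haar measure with $\vol\Lambda_k=1$.

Let $\mathcal U=\mathcal U(L)$ be the set of finite maxima
$$u=\tfrac1k\max_a(\log|s_a|+c_a),\qquad 0\ne s_a\in H^0(X,kL),\quad c_a\in\mathbb R .$$
If the $s_a$ have no common zero, then $u$ is a Fubini--Study potential. The uniform limits of these form the space $\CPSH$ of continuous psh potentials. A lattice $\Lambda\subset H^0(X,kL)$ defines the Fubini--Study potential $u_\Lambda=\frac1k\log\max_{s\in\Lambda}|s|$. The symbol $\sup u$ means the supremum over $\Xan$.

Every $\OO$-point of $\mathcal X$ lies in the smooth locus \cite[\S3.1]{BLR}. Hence for $e\ge1$, each fibre $B$ of $M\to\mathcal X(\OO/\varpi^e)$ is the set of rational points of a closed polydisc in $\Xan$. Let $\zeta_B$ be its Gauss point. It corresponds to the last exceptional divisor of $e$ successive blow-ups of closed points. This divisor has multiplicity one in the special fibre and discrepancy $ne$.

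Fix $e_0$ so large that on each polydisc with $e=e_0$, the measure $dV$ is a multiple of the Haar measure and every $L_i$ has a global section $\sigma$ with $|\sigma|\equiv1$. On such a polydisc we identify $s\in H^0(X,kL)$ with the power series $s/\sigma^k$. The fibres with $e=e_0+j$ are called the \emph{balls of depth $j$}. They form a finite set $\mathcal B_j$, and we put $\Sigma_j=\{\zeta_B\mid B\in\mathcal B_j\}$. For a function $u$ on $\Xan$ and a measure $\mu$ on $M$, set
$$u_{[j]}(x)=u(\zeta_B)\quad(x\in B\in\mathcal B_j),\qquad \Delta_ju=u_{[j-1]}-u_{[j]},\qquad \mu_{[j]}=\sum_{B\in\mathcal B_j}\mu(B)\delta_{\zeta_B}.$$
If $u\in\mathcal U\cup\CPSH$, then $u_{[j]}$ decreases to $u$ on $M$. Also, $\mu_{[j]}\to\mu$ weakly on $\Xan$.

We use Izumi's inequality: for each divisorial point $\xi\in\Xan$,
\begin{equation}\label{izumi}
\sup u\le u(\xi)+C_\xi\qquad(u\in\mathcal U\cup\CPSH).
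\end{equation}
For the components of a regular projective model, this follows by intersecting $\operatorname{div}s$ with each component and using that the special fibre is connected, as in \cite[\S6]{BFJ16}. After blowing up a closed point, the same argument bounds the multiplicity of $\operatorname{div}s$ at that point. The general case then follows from the Izumi--Rees theorem \cite{Rees}.

\subsection{Functionals on the space of probability measures}

We recall some facts about $\CPSH$, see \cite{BE,BGM,CLD}. The operator $\MA$ is continuous under uniform limits and satisfies $\MA((1-\tau)v+\tau w)\ge\tau^n\MA(w)$ for $0\le\tau\le1$. It is local on open sets, which gives the comparison principle
\begin{equation}\label{comp}
\int_{\{u<v\}}\MA(v)\le\int_{\{u<v\}}\MA(u).
\end{equation}
If $\MA(u)=\MA(v)$, then $u-v$ is constant \cite{YZ}.

The energy $\cE$ is the primitive of $\MA$ with $\cE(0)=0$. It is increasing and concave, and $\cE(u+c)=\cE(u)+c$. For $v\in C^0(\Xan)$, the limit
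$$\operatorname{Vol}(v)=\lim_{k\to\infty}\frac1{kN_k}\log\vol\{s\in H^0(X,kL)\mid |s|\le e^{kv}\text{ on }\Xan\}$$
exists. By \cite[Theorem A]{BE} and \cite[Theorem A]{BGM}, for $u\in\CPSH$ and $h\in C^0(\Xan)$ we have
\begin{equation}\label{diff}
\operatorname{Vol}(u)=\cE(u),\qquad \frac d{dt}\Big|_{t=0}\operatorname{Vol}(u+th)=\int h\,\MA(u).
\end{equation}

The pluricomplex energy of a probability measure on $\Xan$ is
$$E(\mu)=\sup_{u\in\CPSH}\Big(\cE(u)-\int u\,d\mu\Big)\ge0.$$
By concavity, the supremum is attained at $u$ if $\MA(u)=\mu$. We often use the entropy inequality $\int f\,d\mu\le\Ent(\mu)+\log\int e^fdV$.

\subsection{A sublevel estimate}

Let $f\ne0$ be a power series over $\K$ which converges on the closed unit polydisc of dimension $r$. For $x\in\OO^r$ and $j\ge0$, let $\|f\|_j$ be the Gauss norm of $f$ on the polydisc of radius $q^{-j}$ containing $x$. Rescale this polydisc to the unit polydisc, rescale $f$ to have norm one, and reduce modulo $\varpi$. This gives a non-zero polynomial $\bar f_j$ over $\mathbb F_q$. Let $d_j$ be its total degree and $o_j$ its multiplicity at the residue class of $x$. We take $x$ uniformly distributed, and write $\mathbf E_j$ for the conditional expectation given $x$ modulo $\varpi^j$.

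\begin{lemma}\label{SZ}
\begin{enumerate}
\item We have $d_{j+1}\le\log_q(\|f\|_j/\|f\|_{j+1})\le o_j\le d_j$ and $\mathbf E_j[o_j]\le d_j/q$.
\item Let $b>0$, and let $G$ be the set of $x$ for which every $\bar f_j$ has degree at most $b$ in each variable. Then
$$\int_G\Big(\frac{\|f\|_0}{|f(x)|}\Big)^{1/(6b\log q)}dx\le e^{r/3}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling, write $f=\sum c_\alpha(t-x)^\alpha$ with $\|f\|_j=\max|c_\alpha|=1$. Then $\|f\|_{j+1}=\max|c_\alpha|q^{-|\alpha|}$. Some $c_\alpha$ with $|\alpha|=o_j$ is a unit, and the last maximum is attained at some $\alpha$ with $|\alpha|=d_{j+1}$. This gives the chain of inequalities in (1).

Next let $g\ne0$ be a polynomial over $\mathbb F_q$, and let $\alpha$ be its leading exponent for the lexicographic order in which $t_r$ comes first. We claim that for $a$ uniform in $\mathbb F_q^r$ and $\lambda\ge0$,
\begin{equation}\label{mgf}
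\mathbf E\,e^{\lambda\operatorname{mult}_ag}\le\prod_{v=1}^r\Big(1+\frac{e^{\lambda\alpha_v}-1}q\Big).
\end{equation}
We follow the proof of the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. Let $g'$ be the coefficient of $t_r^{\alpha_r}$ in $g$, and write $a=(a',a_r)$. Choose a Hasse derivative $\partial$ in the first $r-1$ variables, of order $\operatorname{mult}_{a'}g'$, with $\partial g'(a')\ne0$. Then $h=\partial g(a',\cdot)$ has degree $\alpha_r$, and
$$\operatorname{mult}_ag\le\operatorname{mult}_{a'}g'+\operatorname{mult}_{a_r}h .$$
The multiplicities of $h$ add up to at most $\alpha_r$, so $\sum_{a_r}(e^{\lambda\operatorname{mult}_{a_r}h}-1)\le e^{\lambda\alpha_r}-1$. Induction on $r$ proves \eqref{mgf}. Differentiating at $\lambda=0$ completes the proof of (1).

For (2), take $\lambda=1/(2b)$. Let $G_j$ be the event that $\bar f_0,\dots,\bar f_j$ satisfy the degree bound. We have $e^y-1\le\frac43y$ on $[0,\frac12]$ and $q\ge2$. So \eqref{mgf} gives $\mathbf E_j\,e^{\lambda o_j}\le e^{2\lambda d_j/3}$ on $G_j$. Since $d_{j+1}\le o_j$, the sequence
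$$Y_j=1_{G_j}\exp\Big(\frac\lambda3\sum_{l<j}o_l+\frac{2\lambda}3d_j\Big)$$
is a supermartingale, and $Y_0\le e^{r/3}$. Now use $\log_q(\|f\|_0/|f(x)|)\le\sum_lo_l$ and Fatou's lemma.
\end{proof}

\begin{prop}\label{skoda}
There are $C,\alpha>0$ such that the following hold for all $u\in\mathcal U\cup\CPSH$ and $j\ge1$.
\begin{enumerate}
\item $0\le\Delta_{j+1}u\le\Delta_ju\le C$, and $\int\Delta_ju\,dV+\int(u_{[j]}-u)\,dV\le Cq^{-j}$.
\item If $c>0$ and $\Delta_ju\le c$ on $B\in\mathcal B_j$, then $\int_Be^{(u_{[j]}-u)/(6c)}dV\le e^{n/3}V(B)$.
\item $\int_Me^{-\alpha(u-\sup u)}dV\le C$.
\end{enumerate}
\end{prop}

\begin{proof}
By approximation we may assume $u\in\mathcal U$. Given $B\in\mathcal B_j$, choose a term $v=\frac1k(\log|s|+c_a)$ of $u$ with $v(\zeta_B)=u(\zeta_B)$. Since $v\le u$, on $B$ we have
$$\Delta_jv\le\Delta_ju,\qquad\Delta_{j+1}u\le\Delta_{j+1}v,\qquad u_{[j]}-u\le v_{[j]}-v .$$
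By Lemma \ref{SZ} (1), the reduction of $s$ on $B$, and on all smaller balls, has degree at most $k\Delta_ju/\log q$. It follows that $\Delta_{j+1}u\le\Delta_ju$, and that the mean of $\Delta_{j+1}u$ on $B$ is at most $\Delta_ju/q$. Also $\Delta_1u\le C$ by \eqref{izumi}. This proves (1). Lemma \ref{SZ} (2) gives (2). Finally, (3) follows from (2) with $j=1$ and \eqref{izumi}.
\end{proof}

A large slope at a great depth forces a small volume.

\begin{lemma}\label{jets}
For each $c>0$ there are $c_1,C>0$ with the following property. Let $\Lambda\subset\Lambda_k$ be a lattice such that $\Delta_ju_\Lambda\ge c$ somewhere on $M$. Then
$$\frac1{kN_k}\log\vol\Lambda\le-c_1j+C .$$
Likewise, if $u\in\CPSH$, $u\le0$ and $\Delta_ju\ge c$ somewhere, then $\cE(u)\le-c_1j+C$.
\end{lemma}

\begin{proof}
We may assume $c\le\log q$. By Proposition \ref{skoda} (1), there is $B\in\mathcal B_j$ with $u_\Lambda(\zeta_B)\le-cj$. We use only this inequality. The second assertion therefore follows by taking $\Lambda=\{|s|\le e^{ku}\}$ and using \eqref{diff}.

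Take $x\in B$, and let $t$ be coordinates on the ball of depth $0$, centred at $x$. Let $T$ send a section to its Taylor coefficients of order at most $ck/(2\log q)$. The number $N'$ of these coefficients is at least $c'N_k$, where $c'>0$ depends only on $c$.

Since $L$ is very ample and $M$ is compact, there are sections $\tau_v$ of $L$ with $\tau_v/\sigma=t_v+O(t^2)$ and $\|\tau_v\|\le C$. The images under $T$ of the monomials in $\sigma,\tau_1,\dots,\tau_n$ form a unipotent triangular matrix. Hence $T(\Lambda_k)$ has Haar volume at least $C^{-kN'}$. On the other hand, by the Cauchy inequalities on $B$, every coordinate of $T(\Lambda)$ has absolute value at most $e^{-ckj/2}$. Thus
$$(\vol\Lambda)^{-1}\ge[T\Lambda_k:T\Lambda]\ge\max\{1,\,C^{-k}e^{ckj/2}\}^{N'} .\qedhere$$
\end{proof}

\subsection{Regularization}

We use the test ideals $\tau(Z)\subset\OO_{\mathcal X}$ of effective $\mathbb Q$-divisors $Z$ on $\mathcal X$, introduced in \cite{BMP}. Fix a very ample divisor $\mathcal H$ on $\mathcal X$. The following properties are stated in \cite[Theorem 4.2, Definition 3.1 and Remark 3.2]{FGK}.
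\begin{itemize}
\item[(T1)] $\tau(Z+Z')\subset\tau(Z)\tau(Z')$.
\item[(T2)] If $Z$ is Cartier, then $\tau(Z)=\tau(0)\,\OO_{\mathcal X}(-Z)$. The ideal $\tau(0)$ contains a power of $\varpi$.
\item[(T3)] If $\mathcal D$ is a divisor and $\mathcal D-K_{\mathcal X}-Z$ is ample, then $\tau(Z)\otimes\OO_{\mathcal X}(\mathcal D+n\mathcal H)$ is generated by $+$-stable global sections. Such a section $g$ is a trace from every normal birational model. In particular $\ord_Dg\ge\ord_DZ-a-1$ for every prime divisor $D$ over $\mathcal X$ with discrepancy $a$.
\end{itemize}

\begin{prop}\label{reg}
There are $\kappa_0$ and $C$ with the following property. For every $u\in\mathcal U$ and every integer $\kappa\ge1$, there are sections $g_a\in H^0(X,(\kappa+\kappa_0)L)$, $1\le a\le N_{\kappa+\kappa_0}$, such that $\psi=\frac1\kappa\log\max_a|g_a|$ satisfies
$$u\le\psi\ \text{ on }\Xan,\qquad\psi_{[j]}\le u_{[j]}+Cj/\kappa\ \text{ on }M\quad(j\ge1).$$
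If $u\le0$, the $g_a$ lie in a compact set which depends only on $\kappa$.
\end{prop}

\begin{proof}
Extend $L$ to a line bundle $\mathcal L$ on $\mathcal X$, and put $\mathcal A=K_{\mathcal X}+(n+1)\mathcal H$. Let $s\ne0$ be a section of $k\mathcal L$ on $\mathcal X$, and let $Z=\frac\kappa k\operatorname{div}s$. By (T3), the sheaf $\tau(Z)\otimes(\kappa\mathcal L+\mathcal A)$ is generated by finitely many $+$-stable sections $g$. By (T1) and (T2), we have $\varpi^cs^\kappa\in\tau(Z)^k$ for a fixed $c$. In terms of the model metrics, we obtain
$$q^{-c}|s|^{\kappa/k}\le\max_g|g|\ \text{ on }\Xan,\qquad|g(\zeta_B)|\le q^{n(e_0+j)+1}|s(\zeta_B)|^{\kappa/k}\quad(B\in\mathcal B_j).$$
These inequalities are unaffected by a change of the metric on $L$.

Choose $\kappa_0$ such that $\kappa_0L-\mathcal A|_X$ is globally generated, and multiply the $g$ by a fixed system of generators. Do this for every term of $u$, and multiply by powers of $\varpi$ to absorb the constants. We obtain finitely many sections with the required inequalities. The $\OO$-module which they span has $N_{\kappa+\kappa_0}$ generators, some possibly zero. The last assertion follows from \eqref{izumi}.
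\end{proof}

\begin{cor}\label{chernoff}
Let $\mathcal V\subset\mathcal U$ and $A,\gamma>0$. Assume that $-A\le\sup u\le0$ and $\int e^{-\gamma u}dV\le A$ for all $u\in\mathcal V$. For each $\e>0$ there is $C_\e$ such that for all $N,j\ge1$ and $t\in\mathbb R$,
$$\mathbf P\Big(\exists u\in\mathcal V:\ \frac1N\sum_{l=1}^Nu_{[j]}(x_l)\le-t\Big)\le e^{C_\e j}A^Ne^{-\gamma N(t-\e j)} .$$
\end{cor}

\begin{proof}
Apply Proposition \ref{reg} with $C/\kappa\le\e$. By Proposition \ref{skoda} (1) and \eqref{izumi}, we have $\psi_{[j]}\ge u_{[j]}\ge-C'j$. Hence $\psi_{[j]}$ depends only on the classes of the $g_a$ modulo $\varpi^{C''j}\Lambda_{\kappa+\kappa_0}$, where $C''$ depends on $\kappa$. So at most $e^{C_\e j}$ functions $\psi_{[j]}$ occur.

If $u,u'\in\mathcal V$ give the same $\psi_{[j]}$, then $|u_{[j]}-u'_{[j]}|\le\e j$. Choose one $u$ for each of these functions, and apply Markov's inequality together with $\int e^{-\gamma u_{[j]}}dV\le A$.
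\end{proof}

\section{Coupled free energy and large deviation principle when $\beta\ge0$}

\subsection{The Monge--Amp\`ere equation}

For a non-empty set $\Sigma\subset\Sigma_j$ and a function $f:\Sigma\to\mathbb R$, put
$$P_\Sigma f=\sup\{u\in\CPSH\mid u\le f\text{ on }\Sigma\},\qquad\Lambda_k(f)=\{s\mid|s|\le e^{kf}\text{ on }\Sigma\}.$$

\begin{prop}\label{finite}
\begin{enumerate}
\item We have $P_\Sigma f\in\CPSH$, and $\frac1{kN_k}\log\vol\Lambda_k(f)\to\Phi(f):=\cE(P_\Sigma f)$.
\item For $\nu\in\mathcal P(\Sigma)$, we have $E(\nu)=\max_f(\Phi(f)-\int f\,d\nu)$. The maximum is attained in a compact set independent of $\nu$. If $f$ is a maximizer, then $\MA(P_\Sigma f)=\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\psi^\kappa=\frac1\kappa\log\max|g|$, where $g$ runs over the lattice of sections of $(\kappa+\kappa_0)L$ with $\log|g|\le\kappa f+Cj$ on $\Sigma$. Here $C$ is the constant of Proposition \ref{reg}, which gives $\min f\le P_\Sigma f\le\psi^\kappa$. By \eqref{izumi}, the $\psi^\kappa$ are uniformly bounded. The function $\frac\kappa{\kappa+\kappa_0}\psi^\kappa$ is a Fubini--Study potential, and it is at most $f+O(1/\kappa)$ on $\Sigma$. So it converges uniformly to $P_\Sigma f$.

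If $s\in\Lambda_k(f)$, then $\max\{\frac1k\log|s|,\min f\}\le P_\Sigma f$. Hence $\Lambda_k(f)=\{|s|\le e^{kP_\Sigma f}\}$, and \eqref{diff} gives the limit.

(2) The equality $E(\nu)=\sup_f(\Phi(f)-\int f\,d\nu)$ follows from the definitions. In this supremum we may take $f=u|_\Sigma$ with $u\in\CPSH$ and $\sup u=0$. These functions are bounded by \eqref{izumi}, so there is a maximizer $f$. For $h\in C^0(\Xan)$, we have
$$\operatorname{Vol}(P_\Sigma f+th)\le\Phi(f+th|_\Sigma)\le\Phi(f)+t\int h\,d\nu,$$
with equality at $t=0$. By \eqref{diff}, $\int h\,\MA(P_\Sigma f)=\int h\,d\nu$.
\end{proof}

For $\nu\in\mathcal P(\Sigma_j)$, let $u^\nu$ be the solution of $\MA(u)=\nu$ with $\sup u=0$. Take $\Sigma=\operatorname{supp}\nu$ above. We see that any $v\in\CPSH$ with $v\le u^\nu$ on $\operatorname{supp}\nu$ satisfies $v\le u^\nu$ everywhere.

\begin{lemma}\label{stab}
Let $\nu\in\mathcal P(\Sigma_j)$ satisfy $\int e^{-\alpha'(w-\sup w)}d\nu\le A$ for all $w\in\CPSH$. Let $v\in\CPSH$ with $-A\le v\le0$, and put $\theta(s)=\nu\{u^\nu<v-s\}$. There are $\e_0,C>0$, depending only on $n,\alpha',A$, such that
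$$\theta(s)\le\e_0\quad\Longrightarrow\quad u^\nu\ge v-s-C\theta(s)^{1/2n}\ \text{ on }\Xan .$$
\end{lemma}

\begin{proof}
Write $u=u^\nu$, and assume $0<\theta(s)<1/3$. Put $\tau=(3\theta(s))^{1/n}$ and $s'=s+\theta(s)^{1/2n}$. Suppose that $\theta(s')>0$. Let $G=\{u<v-s'\}$, and solve $\MA(w)=\nu|_G/\theta(s')$ with $\sup w=0$. Put $T=\frac1{\alpha'}\log(2A/\theta(s'))$. Then $G'=G\cap\{w\ge-T\}$ has $\MA(w)$-measure at least $1/2$.

The potential $v'=(1-\tau)v+\tau w-s-\tau A$ satisfies $v'\le v-s$. If $\tau(T+A)\le s'-s$, then $G'\subset\{u<v'\}$, and \eqref{comp} gives
$$\frac{\tau^n}2\le\int_{\{u<v'\}}\MA(v')\le\theta(s)=\frac{\tau^n}3 .$$
This is absurd. Hence $T+A>3^{-1/n}\theta(s)^{-1/2n}$, which implies $\theta(s')\le\theta(s)/2$ if $\e_0$ is small. By iteration, $\theta$ vanishes at $s+C\theta(s)^{1/2n}$. The desired inequality therefore holds on $\operatorname{supp}\nu$, and hence everywhere.
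\end{proof}

\begin{thm}\label{CY}
Let $\mu\in\mathcal P(M)$ have density in $L^2(dV)$. There is a unique $u^\mu\in\CPSH$ with $\MA(u^\mu)=\mu$ and $\sup u^\mu=0$, and $u^{\mu_{[j]}}\to u^\mu$ uniformly. On any set of measures with densities bounded in $L^2$, the map $\mu\mapsto u^\mu$ is continuous from the weak topology to $C^0(\Xan)$.
\end{thm}

\begin{proof}
Let $\mu^r$ be measures with densities bounded in $L^2$, and let $j_r\to\infty$. Let $u^r$ be the potential of $\nu^r=\mu^r_{[j_r]}$. We claim that a subsequence of $(u^r)$ converges uniformly.

By Proposition \ref{skoda} (3), the inequality $w_{[j]}\ge w$ and Cauchy--Schwarz, the measures $\nu^r$ satisfy the assumption of Lemma \ref{stab} with $\alpha'=\alpha/2$ and a fixed $A$. Taking $v=0$, we see that the $u^r$ are uniformly bounded. Pass to a subsequence which converges on every $\Sigma_j$. For $j\le j_r$, Proposition \ref{skoda} (1) gives
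$$\int\big|u^{r'}_{[j_r]}-u^r_{[j_r]}\big|\,dV\le\max_{\Sigma_j}|u^{r'}-u^r|+Cq^{-j}.$$
So the left hand side tends to $0$ as $r,r'\to\infty$. Hence $\nu^r\{u^r<u^{r'}-s\}\to0$ for every $s>0$. Lemma \ref{stab} with $v=u^{r'}$ shows that the subsequence is uniformly Cauchy. This proves the claim.

Take $\mu^r=\mu$. Every limit solves $\MA(u)=\mu$, and uniqueness gives convergence of the whole sequence. For the last assertion, let $\mu^r\to\mu$ weakly, and choose $j_r$ so large that $\|u^r-u^{\mu^r}\|_\infty\le1/r$. The claim and the continuity of $\MA$ show that $u^{\mu^r}\to u^\mu$.
\end{proof}

\subsection{Minimizers of the coupled free energy}

\begin{lemma}\label{Econt}
For $\mu\in\mathcal P(M)$, the sequence $E(\mu_{[j]})$ increases to $E(\mu)$. On each set $\{\Ent\le T\}$, the convergence is uniform, and $E$ is bounded and weakly continuous.
\end{lemma}

\begin{proof}
The first assertion follows from $u_{[j]}\searrow u$. Let $\Ent(\mu)\le T$ and $\sup u=0$. By Proposition \ref{skoda} (3) and the entropy inequality, $\int u\,d\mu\ge-T'$ for a constant $T'$. So $E(\mu)\le T'$, and in the definition of $E(\mu)$ we may assume $\cE(u)\ge-T'$.

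Given $c>0$, Lemma \ref{jets} shows that $\Delta_ju\le c$ for $j\ge j(c,T)$. By Proposition \ref{sko}(2) we then get $\int(u_{[j]}-u)\,d\mu\le6c(T+n/3)$. This proves uniform convergence. Finally, $\mu\mapsto E(\mu_{[j]})$ is continuous by Proposition \ref{finite} (2).
\end{proof}

For $\mu$ as in Theorem \ref{CY}, we write $\varphi_i^\mu$ for its normalized potential with respect to $L_i$.

\begin{thm}\label{AY}
For $\beta\ge0$, equation \eqref{KE} has a solution, unique up to constants. Its Monge--Amp\`ere measure is the only minimizer of $F_\beta$.
\end{thm}

\begin{proof}
Let $R(\mu)$ be the right hand side of \eqref{KE} with $\varphi_i=\varphi_i^\mu$. We have $\varphi_i^\mu\le0$ and $\int\varphi_i^\mu dV\ge-C$. So $R(\mu)\le C_0\,dV$ for a constant $C_0\ge1$, by Jensen's inequality. By Theorem \ref{CY}, $R$ is a continuous self-map of the compact convex set $\{\mu\le C_0\,dV\}$. It has a fixed point by the Schauder--Tychonoff theorem.

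Let $(\varphi_i)$ be any solution, with measure $\mu$. For $\nu$ of finite entropy,
$$F_\beta(\nu)\ge\Ent(\nu)+\beta\sum_i\Big(\cE_i(\varphi_i)-\int\varphi_i\,d\nu\Big)=\Ent(\nu|\mu)+F_\beta(\mu),$$
where $\Ent(\nu|\mu)$ is the relative entropy. So $\mu$ is the only minimizer, and it determines the $\varphi_i$ up to constants.
\end{proof}

\subsection{Slater determinants and lattices}

In this subsection we consider a single line bundle $L$, and we put $N=N_k$. Let $S$ be a basis of $\Lambda_k$, and let $H=-\frac1k\log|\det S|\ge0$. For $x\in M^N$ with $x_l\in B_l\in\mathcal B_j$, put
$$H_{[j]}(x)=-\tfrac1k\log\|\det S\|_{B_1\times\dots\times B_N},$$
where the norm is the Gauss norm on the product polydisc. Then $0\le H_{[j]}\le H$. For $\nu\in\mathcal P(\Sigma_j)$ we define the quantized energy
\begin{equation}\label{Ek}
E^{(k)}(\nu)=\sup_\Lambda\Big(\frac1{kN}\log\vol\Lambda-\int u_\Lambda\,d\nu\Big),
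\end{equation}
where $\Lambda$ runs over the lattices in $H^0(X,kL)$. The expression is invariant under scaling $\Lambda$. So we may assume $\Lambda\subset\Lambda_k$ and $\Lambda\not\subset\varpi\Lambda_k$, and then $-\log q\le\sup u_\Lambda\le0$.

A basis $\mathbf s=(s_a)$ of $\Lambda_k$ defines the \emph{basis type potential} $u_{\mathbf s}=\frac1{kN}\sum_a\log|s_a|\in\mathcal U$. By \eqref{izumi}, we have $-C\le\sup u_{\mathbf s}\le0$.

\begin{lemma}\label{quant}
For fixed $j$, we have $E^{(k)}\to E$ uniformly on $\mathcal P(\Sigma_j)$. Moreover, $E^{(k)}(\nu)\le\sup_{\mathbf s}\big(-\int u_{\mathbf s}\,d\nu\big)$.
\end{lemma}

\begin{proof}
Put $\Phi_k(f)=\frac1{kN}\log\vol\Lambda_k(f)$ for $f:\Sigma_j\to\mathbb R$. We have $u_{\Lambda_k(f)}\le f$ on $\Sigma_j$, and $\Lambda\subset\Lambda_k(u_\Lambda|_{\Sigma_j})$. Hence $E^{(k)}(\nu)=\sup_f(\Phi_k(f)-\int f\,d\nu)$. By \eqref{izumi}, $f$ may be restricted to a bounded set independent of $k$. The functions $\Phi_k$ are increasing and converge pointwise to the continuous function $\Phi$. So they converge locally uniformly, and Proposition \ref{finite} gives the first assertion.

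By the theory of elementary divisors, $\Lambda=\bigoplus_a\OO\varpi^{e_a}s_a$ for some basis $\mathbf s$ of $\Lambda_k$. Then $u_\Lambda\ge u_{\mathbf s}+\frac1{kN}\log\vol\Lambda$. This proves the second assertion.
\end{proof}

The next lemma is a min-max formula of the type known for valuated matroids \cite{Mur}.

\begin{lemma}\label{dual}
We have $H_{[j]}(x)=NE^{(k)}(\delta_N(x)_{[j]})$, and the supremum in \eqref{Ek} is attained. Let $j\ge1$, and let $\Lambda$ attain it. Then the reduction of $\det S$ on $\prod_lB_l$ has degree at most $k\,\Delta_ju_\Lambda(x_l)/\log q$ in the coordinates of the $l$-th factor.
\end{lemma}

\begin{proof}
Put $\|\Lambda\|_l=\max_{s\in\Lambda}|s(\zeta_{B_l})|\in q^{\mathbb Z}$. Expanding the determinant of a basis of $\Lambda$, we get
\begin{equation}\label{had}
\|\det S\|_{\prod B_l}\le(\vol\Lambda)^{-1}\prod_l\|\Lambda\|_l .
\end{equation}
The right hand side lies in $q^{\mathbb Z}$, so some $\Lambda$ minimizes it. We must show that equality holds for this $\Lambda$.

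Rescaling $\|\Lambda\|_l$ to one and reducing gives a linear map $\rho_l:\Lambda/\varpi\Lambda\to\mathbb F_q[t]$. Let $W_l\subset(\Lambda/\varpi\Lambda)^*$ be the span of the coefficients of $\rho_l$. Suppose that $d:=\dim\sum_{l\in J}W_l<|J|$ for some set $J$ of indices. Let $\Lambda'\subset\Lambda$ be the preimage of the common kernel of the $\rho_l$, $l\in J$. It has index $q^d$, and $\|\Lambda'\|_l\le\|\Lambda\|_l/q$ for $l\in J$. This contradicts minimality.

By Rado's theorem \cite{Rado}, we can therefore choose one coefficient of each $\rho_l$ so that the $N$ chosen functionals are linearly independent. This means that $\det\big(\rho_l(s_a)(t_l)\big)_{a,l}\ne0$ for a basis $(s_a)$ of $\Lambda$. So equality holds in \eqref{had}, and this determinant is the reduction of $\det S$.

If $\rho_l(s)\ne0$, then $|s(\zeta_{B_l})|=\|\Lambda\|_l$. Lemma \ref{SZ} (1) then gives $\deg\rho_l(s)\le k\,\Delta_ju_\Lambda(x_l)/\log q$.
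\end{proof}

We now prove the key estimate. It is important that it holds for all depths $j$ at once, including those which are large compared with $N$.

\begin{prop}\label{key}
For each $A>0$ there are $a,C,N_0>0$ such that for all $N\ge N_0$, $j\ge1$ and $s>0$,
$$\mathbf P\big(H-H_{[j]}>sN\big)\le C^Ne^{-ajN}+e^{nN}e^{-AsN}.$$
\end{prop}

\begin{proof}
Put $c=1/(6A)$. Let $\Omega_j$ be the event that the reduction of $\det S$ on the product polydisc of depth $j$ has degree greater than $ck/\log q$ in some variable.

Let $x\in\Omega_j$, and let $\Lambda$ be a normalized lattice attaining \eqref{Ek}. By Lemma \ref{dual}, $\Delta_ju_\Lambda>c$ somewhere. Using $H_{[j]}\ge0$ and Lemma \ref{jets}, we obtain
$$\frac1N\sum_l(u_\Lambda)_{[j]}(x_l)\le\frac1{kN}\log\vol\Lambda\le-c_1j+C .$$
By Proposition \ref{skoda} (3), Corollary \ref{chernoff} applies to the family of all normalized $u_\Lambda$, with $\gamma=\alpha$ and $\e=c_1/2$. For $N$ larger than a constant independent of $j$, it gives $\mathbf P(\Omega_j)\le C^Ne^{-ajN}$ with $a=\alpha c_1/4$. After enlarging $C$, the same bound holds for $\Omega=\bigcup_{j'\ge j}\Omega_{j'}$.

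Now apply Lemma \ref{SZ} (2) to $\det S$ on each product of balls of depth $j$, with $r=nN$ and $b=ck/\log q$. We get
$$\int_{M^N\setminus\Omega}e^{A(H-H_{[j]})}d\mathbf P\le e^{nN/3}.$$
Markov's inequality completes the proof.
\end{proof}

\subsection{Large deviation principle}

We return to the coupled Hamiltonian $H^{(N)}=\sum_iH_i$, and we put $H^{(N)}_{[j]}=\sum_i(H_i)_{[j]}$.

\begin{thm}\label{LDP}
Assume either that $\beta\ge0$, or that $\beta<0$ and $\limsup_N\frac1N\log Z_{N,\beta'}<\infty$ for some $\beta'<\beta$. Then $-\frac1N\log Z_{N,\beta}\to\inf F_\beta$, and $\Gamma_{N,\beta}$ satisfies an LDP with speed $N$ and good rate function $F_\beta-\inf F_\beta$.
\end{thm}

\begin{proof}
By Lemmas \ref{quant} and \ref{dual}, and since $N_i/N\to1$, we have for each fixed $j$
$$\sup_{M^N}\Big|\tfrac1NH^{(N)}_{[j]}-E^{\rm cp}\big((\delta_N)_{[j]}\big)\Big|\to0 .$$
In Proposition \ref{key}, let $N\to\infty$, then $j\to\infty$, and then $A\to\infty$. It follows that for every $s>0$,
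$$\lim_{j\to\infty}\limsup_{N\to\infty}\frac1N\log\mathbf P\Big(\big|\tfrac1NH^{(N)}-E^{\rm cp}((\delta_N)_{[j]})\big|>s\Big)=-\infty .$$
The functions $\mu\mapsto E^{\rm cp}(\mu_{[j]})$ are continuous. By Lemma \ref{Econt}, they converge to $E^{\rm cp}$ uniformly on the sublevel sets of $\Ent$.

We apply Sanov's theorem and the extended contraction principle \cite[Theorem 4.2.23]{DZ}. Under $\mathbf P$, the pair $(\delta_N,H^{(N)}/N)$ satisfies an LDP with a good rate function. Its value at $(\mu,e)$ is $\Ent(\mu)$ if $e=E^{\rm cp}(\mu)$, and $+\infty$ otherwise.

Finally, we tilt by $e^{-\beta Ne}$ using Varadhan's lemma \cite[\S4.3]{DZ}, and we project to the first factor. The required moment condition holds for $\beta\ge0$ because $H^{(N)}\ge0$. For $\beta<0$ it is our assumption.
\end{proof}

\section{Coupled free energy and stability when $\beta<0$}

In this section $L=\sum_iL_i$ and $S(D)=\sum_iS_{L_i}(D)$. A \emph{coupled basis type potential} of levels $(k_i)$ is a sum $u=\sum_iu_{\mathbf s_i}$, where $u_{\mathbf s_i}$ is a basis type potential for $k_iL_i$. It belongs to $\mathcal U(L)$ and satisfies $-C\le\sup u\le0$.

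\subsection{Integrability of basis type potentials}

\begin{lemma}\label{slope}
Let $D$ be a prime divisor over $X_{\overline\K}$, and let $\e>0$. There are points $\xi_t\in\Xan$, defined for all large $t$, and constants $C,k_0$ with the following properties.
\begin{enumerate}
\item For every section $g\ne0$ of a multiple of $L$, we have $\log|g(\xi_t)|\le-t\ord_Dg+O(1)$ as $t\to\infty$.
\item Every coupled basis type potential of levels $k_i\ge k_0$ satisfies $u(\xi_t)\ge-(S(D)+\e)t-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a finite extension $\K'$, realize $D$ on a smooth birational model. Choose a smooth rational point of $D$ and local coordinates $y$ there with $D=\{y_1=0\}$. On a polydisc of small radius $\rho\in q^{\mathbb Z}$, trivialize each $L_i$ by a section $\sigma$ with $|\sigma|\equiv1$. We take for $\xi_t$ the image in $\Xan$ of the monomial point with radii $(e^{-t},r_2,\dots,r_n)$, where the $r_v$ are chosen below. Then (1) is clear. The same choice of radii will work for all $i$, so for (2) we treat one line bundle, with $N=N_k$.

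We first prove a crude bound. Let $s=\sum c_\alpha y^\alpha$ belong to a basis of $\Lambda_k$. We have $|c_\alpha|\rho^{|\alpha|}\le1$ for all $\alpha$. Apply \eqref{izumi} at the divisorial point with all radii equal to $\rho/q$. We find $\alpha$ with $|c_\alpha|(\rho/q)^{|\alpha|}\ge C^{-k}$, and therefore $|\alpha|\le C_0k$. Hence
\begin{equation}\label{crude}
\log|s(\xi_t)|\ge-C_0kt-Ck,
\end{equation}
where $C_0$ does not depend on the radii.

Let $\Gamma_k\subset\mathbb N^n$ be the set of lexicographically smallest exponents of the non-zero sections of level $k$ over $\K'$. It has $N$ elements, and $\frac1{kN}\sum_{\alpha\in\Gamma_k}\alpha_1$ converges to the expected vanishing order along $D$ \cite{BlJ}.

Fix $\eta>0$. By \cite[Proposition 3.1]{LM}, there are finitely many sections over $\K'$, including $\sigma$, whose products realize a subset $\Gamma'_k\subset\Gamma_k$ with $N':=|\Gamma_k'|\ge(1-\eta)N$ for all large $k$. We scale these sections to have norm at most one. Choose $r_n\gg\dots\gg r_2$ small, in this order. For large $t$, the lexicographically smallest term of each of these sections then strictly dominates its other terms at $\xi_t$.

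For each $\alpha\in\Gamma'_k$, choose a product $\tau_\alpha$ with exponent $\alpha$. The $\tau_\alpha$ are orthogonal for the norm defined by the monomial point, and $|\tau_\alpha(\xi_t)|\ge C^{-k}e^{-t\alpha_1}$.

Let $\mathbf s$ be a basis of $\Lambda_k$. Taking traces from $\K'$ to $\K$, we see that the coefficients of the $\tau_\alpha$ in this basis are bounded by a constant. Expand $\bigwedge_\alpha\tau_\alpha$ in the basis $\mathbf s$. We find a set $J$ of $N'$ indices with
$$\prod_{a\in J}|s_a(\xi_t)|\ge C^{-N}\prod_{\alpha\in\Gamma'_k}|\tau_\alpha(\xi_t)| .$$
For the remaining indices we use \eqref{crude}. This gives
$$u_{\mathbf s}(\xi_t)\ge-t\Big(\frac1{kN}\sum_{\alpha\in\Gamma_k}\alpha_1+\eta C_0\Big)-C ,$$
and (2) follows by taking $\eta$ small.
\end{proof}

The next lemma is a $p$-adic version of the semicontinuity theorem of Demailly--Koll\'ar \cite{DK}, for the geometric log canonical threshold. For a tuple $g=(g_a)$ of sections, we write $|g|=\max_a|g_a|$.

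\begin{lemma}\label{semi}
Let $g^0$ be a non-zero tuple of sections of a multiple of $L$, with base ideal $\mathfrak a$, and let $0<c<\operatorname{lct}(X_{\overline\K},\mathfrak a)$. There is $C$ such that $V\{|g|\le r\}\le Cr^c$ for all $r>0$ and all tuples $g$ close to $g^0$.
\end{lemma}

\begin{proof}
Choose $c<c'<\operatorname{lct}(X_{\overline\K},\mathfrak a)$. Let $T$ be the affine space of tuples, and choose an integer $l$ with $\dim T/l\le c'-c$. On $T\times X^l$, let $\mathfrak A$ be the product of the $l$ pull-backs of the universal base ideal.

The restriction of the pair $(T\times X^l,\mathfrak A^{c'})$ to the fibre over $g^0$ is a product of klt pairs, and hence is klt. By inversion of adjunction \cite[\S9.5]{Laz} and properness of $X$, the pair is klt over a Zariski neighbourhood of $g^0$. A change of variables on a log resolution gives
$$\int_U\Big(\int_M|g|^{-c'}dV\Big)^ldg<\infty$$
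for a small ball $U\subset T(\K)$ around $g^0$.

Let $g\in U$ and let $r$ be small. The set $\{|g|\le r\}$ does not change when $g$ moves in a ball of radius $r$. So $r^{\dim T}\big(r^{-c'}V\{|g|\le r\}\big)^l\le C$.
\end{proof}

\begin{prop}\label{basis}
Let $0<\gamma<\delta$. There are $C,k_0$ such that $\int e^{-\gamma u}dV\le C$ for all coupled basis type potentials of levels $k_i\ge k_0$.
\end{prop}

\begin{proof}
Suppose not. Then there are such potentials $u^r$, with all levels tending to infinity, for which the integrals tend to infinity. Choose $\gamma'<\delta$ and $\e>0$ with $(1-2\e)\gamma'>\gamma$. For $t\ge1$, put $j=\lceil\gamma't/\log q\rceil$.

Apply Proposition \ref{skoda} (1) and (2) with $c=\e/(6\gamma')$. For every $u\in\mathcal U$ we get
\begin{equation}\label{tail1}
V\{u_{[j]}-u\ge\e t\}\le V\{\Delta_ju>c\}+e^{n/3}e^{-\gamma't}\le Ce^{-\gamma't}.
\end{equation}
Fix $\kappa$ so large that the error $Cj/\kappa$ in Proposition \ref{reg} is at most $\e t$ for all $t\ge1$. Let $\psi^r=\frac1\kappa\log|g^r|$ be the regularization of $u^r$. After passing to a subsequence, $g^r$ converges to a tuple $g^0$.

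Let $D$ be a prime divisor over $X_{\overline\K}$. Since $u^r\le\psi^r$ on $\Xan$, Lemma \ref{slope} (2) gives
$$\tfrac1\kappa\log|g^0(\xi_t)|\ge-(S(D)+\e')t-C_{\e'}$$
for any $\e'>0$ and the corresponding points $\xi_t$. So $g^0\ne0$, and by Lemma \ref{slope} (1) its base ideal satisfies $\ord_D\mathfrak a\le\kappa S(D)\le\kappa A_X(D)/\delta$. Thus $\operatorname{lct}(X_{\overline\K},\mathfrak a)\ge\delta/\kappa$.

By Lemma \ref{semi}, $V\{\psi^r\le-t\}\le Ce^{-\gamma't}$ for all $t$ and all large $r$. Since $\psi^r\le\psi^r_{[j]}\le u^r_{[j]}+\e t$ on $M$, we have
$$\{u^r\le-t\}\subset\{\psi^r\le-(1-2\e)t\}\cup\{u^r_{[j]}-u^r\ge\e t\}.$$
Together with \eqref{tail1}, this gives $V\{u^r\le-t\}\le Ce^{-(1-2\e)\gamma't}$. So the integrals $\int e^{-\gamma u^r}dV$ are bounded, a contradiction.
\end{proof}

\subsection{Coercivity and the existence of K\"ahler--Einstein metrics}

\begin{thm}\label{threshold}
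For $0<\gamma<\delta$, there is $C$ such that $\gamma E^{\rm cp}\le\Ent+C$ on $\mathcal P(M)$. Conversely, let $D$ be a prime divisor over $X$ with a smooth $\K$-point. If $\gamma>A_X(D)/S(D)$, then $F_{-\gamma}$ is unbounded from below.
\end{thm}

\begin{proof}
Let $u$ be a coupled basis type potential of large levels. By Proposition \ref{basis} and the entropy inequality,
$$-\gamma\int u\,d\mu_{[j]}\le-\gamma\int u\,d\mu\le\Ent(\mu)+C .$$
By Lemma \ref{quant}, $\gamma E^{\rm cp}(\mu_{[j]})\le\Ent(\mu)+C$. Letting $j\to\infty$ proves the first assertion.

For the converse, note that the smooth $\K$-points of $D$ are Zariski dense in $D$. Take coordinates $y$ and a radius $\rho$ as in the proof of Lemma \ref{slope}, at a general such point. Near this point, the map to $X$ is an open immersion away from $D$, and its Jacobian is a unit times $y_1^{A_X(D)-1}$. For large $t\in(\log q)\mathbb N$, let $\mu_t$ be the normalized restriction of $dV$ to the set
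$$\{|y_1|=e^{-t},\ |y_v|\le\rho\text{ for }v\ge2\}.$$
Then $\Ent(\mu_t)=tA_X(D)+O(1)$.

Fix $i$, and choose a basis $(s_a)$ of $\Lambda_k\subset H^0(X,kL_i)$ compatible with the filtration by $\ord_D$. Let $\Lambda$ be the lattice spanned by the sections $\varpi^{-(t/\log q)\ord_Ds_a}s_a$. By the Schwarz lemma, and since $\ord_Ds_a\le Ck$, we have $u_\Lambda\le C$ on the analytic domain defined by the same inequalities as above. For large $j$, this domain contains the support of $(\mu_t)_{[j]}$. Moreover,
$$\frac1{kN_k}\log\vol\Lambda=\frac t{kN_k}\sum_a\ord_Ds_a\to tS_{L_i}(D).$$
By Lemma \ref{quant}, $E_i(\mu_t)\ge tS_{L_i}(D)-C$. Hence $F_{-\gamma}(\mu_t)\to-\infty$.
\end{proof}

\begin{thm}\label{exist}
Let $-\delta<\beta<0$. Then $F_\beta$ has a minimizer. Every minimizer $\mu$ has density in $L^2(dV)$, and $(\varphi_i^\mu)_i$ solves \eqref{KE}.
\end{thm}

\begin{proof}
By Theorem \ref{threshold}, we have $F_\beta\ge\e\,\Ent-C$ for some $\e>0$. By Lemma \ref{Econt}, $F_\beta$ is lower semicontinuous on the compact sublevel sets of $\Ent$. So a minimizer exists.

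Let $\mu$ be any minimizer, and let $\varphi_i^j$ be the normalized potential of $\mu_{[j]}$ with respect to $L_i$. Put
$$w_j=\sum_i(\varphi_i^j)_{[j]},\qquad z_j=\int e^{\beta w_j}dV\ge1,\qquad\nu_j=z_j^{-1}e^{\beta w_j}dV .$$
For every $\nu\in\mathcal P(M)$, we have $E^{\rm cp}(\nu)\ge E^{\rm cp}(\nu_{[j]})\ge E^{\rm cp}(\mu_{[j]})-\int w_j\,d(\nu-\mu)$. Since $\beta<0$, it follows that
$$F_\beta(\mu)\le F_\beta(\nu_j)\le-\log z_j+\beta E^{\rm cp}(\mu_{[j]})+\beta\int w_j\,d\mu .$$
This can be rewritten as
$$\Ent(\mu|\nu_j)\le|\beta|\big(E^{\rm cp}(\mu)-E^{\rm cp}(\mu_{[j]})\big).$$
The right hand side tends to $0$. By Pinsker's inequality, $\nu_j\to\mu$ in total variation.

Next, $\cE_i(\varphi_i^j)\ge\int\varphi_i^j\,d\mu_{[j]}\ge\int\varphi_i^j\,d\mu\ge-C$, because $\mu$ has finite entropy. By Lemma \ref{jets}, for each $c>0$ there is a depth $j_1$ such that $\Delta_{j_1}\varphi_i^j\le c$ for all $i$ and $j$. By Proposition \ref{skoda} (1) and (2), the integrals $\int e^{-\varphi_i^j/(6c)}dV$ are bounded independently of $j$. Taking $c$ small and using H\"older's inequality, we see that the densities of the $\nu_j$ are bounded in $L^2$.

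Hence $\mu$ has density in $L^2$. By Theorem \ref{CY}, $\varphi_i^j\to\varphi_i^\mu$ uniformly. So $w_j\to\sum_i\varphi_i^\mu$ boundedly on $M$, and $\mu=\lim\nu_j$ is the right hand side of \eqref{KE}.
\end{proof}

\subsection{Large deviation principle at negative temperature}

\begin{thm}\label{LDP-}
For $0<\gamma<\delta$, there is $C$ such that $Z_{N,-\gamma}\le C^N$ for all large $N$. Consequently, the conclusions of Theorem \ref{LDP} hold for every $\beta>-\delta$.
\end{thm}

\begin{proof}
Choose $\gamma'<\delta$ and $\e>0$ with $(1-3\e)\gamma'>\gamma$. Apply Proposition \ref{key} to each $L_i$, with $A$ large, and recall that $N_i/N\to1$. We find $R\ge1$ such that, for all large $N$, all $t\ge1$ and $j=\lceil Rt\rceil$,
$$\mathbf P\big(H^{(N)}-H^{(N)}_{[j]}>\e tN\big)\le C^Ne^{-\gamma'tN}.$$

By Lemmas \ref{quant} and \ref{dual}, and since basis type potentials are non-positive,
$$H^{(N)}_{[j]}(x)\le\sup_u\Big(-\sum_{l=1}^Nu_{[j]}(x_l)\Big),$$
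where $u$ runs over the coupled basis type potentials of levels $(k_i)$. By Proposition \ref{basis}, Corollary \ref{chernoff} applies to this family with exponent $\gamma'$. We use it with $\e/(2R)$ in place of $\e$. Since $j\le2Rt$, we obtain
$$\mathbf P\big(H^{(N)}_{[j]}>(1-\e)tN\big)\le e^{C't}C^Ne^{-\gamma'(1-2\e)tN},$$
with $C'$ independent of $N$ and $t$.

Thus for $N$ large, independently of $t\ge1$, we have
$$\mathbf P(H^{(N)}>tN)\le C^Ne^{-\gamma'(1-3\e)tN}.$$
Integration in $t$ gives $Z_{N,-\gamma}\le C^N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{YTD}]
Part (1) is the case $\beta=-1$ of Theorems \ref{exist} and \ref{LDP-}. Indeed, the rate function is good and vanishes only at K\"ahler--Einstein volume forms.

For (2), good reduction implies Hypothesis \ref{hyp} over every finite extension $\K'$ with $X(\K')\ne\emptyset$. Every prime divisor over $X_{\overline\K}$ has a smooth rational point over some such $\K'$. So Theorem \ref{threshold} gives $\delta=\inf_{\K'}\delta_{\K'}$, which proves (2).
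\end{proof}

\begin{rem}
The condition $\delta>1$ is not necessary for existence. The group $GL_{n+1}(\OO)$ acts transitively on $\mathbb P^n(\K)$, and it preserves the standard metric and its volume form $dV$. By uniqueness in Theorem \ref{CY}, the solution of $\MA(u)=dV$ is invariant, and hence constant on $\mathbb P^n(\K)$. It is therefore a K\"ahler--Einstein metric.
\end{rem}

\end{document}
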